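\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\dist{{\rm dist}\,}

\begin{document}

\title[Rate of convergence of the Abelian sandpile]
{On the rate of convergence of the Abelian sandpile to its scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the single-source Abelian sandpile on $\bZ^d$, $d\ge2$, converges to its scaling limit at an explicit algebraic rate. The estimates cover the odometer, the density of chips in mesoscopic cubes, and the shape of the pile. We also obtain an algebraic rate for the identity of the sandpile group of any bounded convex domain. The limit equation is degenerate and neither convex nor concave, and no description of it is used. The main tool is a cut-off equation whose principal part for large second-order derivatives is the Laplacian.
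\end{abstract}

\maketitle

\section{Introduction}

Bounds on the Abelian sandpile of \cite{BTW,Dh} grown from $n$ chips at the origin were obtained by Le Borgne and Rossin \cite{LR} in the plane, and by Fey and Redig \cite{FR} and Levine and Peres \cite{LP} in $\bZ^d$. They show that the diameter of the pile is of order $n^{1/d}$, but the gap between the inner and outer bounds is of the same order. Using the least action principle of \cite{FLP}, Pegden and Smart \cite{PS1} proved that the pile, rescaled by $n^{-1/d}$, has a weak-$*$ limit. This limit is governed by a fully nonlinear elliptic equation, which for $d=2$ was described by Levine, Pegden, and Smart \cite{LPS1,LPS2} in terms of an Apollonian circle packing. Aleksanyan and Shahgholian \cite{AS} proved that the limit has Lipschitz boundary, and Bou-Rabee \cite{BR} proved convergence for random initial configurations.

The proof in \cite{PS1} is by compactness, and it leaves open how fast the convergence is. The closest quantitative result is in \cite{PS2}. There an algebraic rate is proved for a Dirichlet problem in a square whose limit is known explicitly and is piecewise quadratic. For the single-source pile we know of no earlier rate in any dimension $d\geq2$. Here we prove an algebraic rate in all these dimensions, together with a shape theorem with a power-saving error.

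The difficulty is the following. In \cite{PS1} two subsequential limits are compared at a point where both are twice differentiable, and nothing controls the scale at which their Taylor expansions become accurate. For uniformly elliptic and parabolic equations such control was obtained by Caffarelli and Souganidis \cite{CS}, Krylov \cite{Kr15}, and Turanova \cite{Tu}, who apply estimates of Lin's type \cite{Lin} to derivatives or differences of solutions. The sandpile equation is not uniformly elliptic. Already for $d=2$ the set of Hessians satisfying it contains rank-one segments.

We get around this by using the main idea of Krylov's article \cite{Kr13}. There an equation which is close to a convex one for large Hessians inherits second-order estimates, however nonconvex it is for bounded Hessians. Solutions are then reached through cut-off equations, with estimates independent of the cut-off. A sandpile has this structure, since the Laplacian of its odometer is bounded away from the source. We impose the same structure on an auxiliary problem. Namely, we cut off the degenerate nonconvex operator so that it becomes a bounded perturbation of the Laplacian. The theorems of \cite{Kr13} do not apply to the resulting nonlocal equation, and we prove what is needed directly.

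The cut-off equation contains a parameter, which interpolates between testing by paraboloids from below and from above at a fixed scale $h$. We bound the dependence of the solution on this parameter by an argument of Alexandrov's type, in which translations are counted along with slopes. This replaces twice differentiability.

Several other ingredients have earlier sources. Testing at a fixed scale comes from \cite{CS}, and the operators $F^\pm$ below are related to the games of \cite{KS}. Theorem \ref{thm:touch} plays the role which Jensen's maximum principle \cite{Je} has in the qualitative theory. Lemma \ref{lem:patch} is a quantitative form of the patching construction of \cite{PS1}. The reflection argument in Lemma \ref{lem:mono} is that of \cite{AS}. Lemma \ref{lem:growth} is the usual nondegeneracy argument for obstacle problems, whose use for sandpiles goes back at least to \cite{LP}.

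\section{Main result}

Let $d\ge2$ and let $e_1,\dots,e_d$ be the standard basis of $\bR^d$. We write $B_r(x)$ for the open ball of radius $r$ centered at $x$, $B_r=B_r(0)$, and $\fint$ for the average. The set of symmetric $d\times d$ matrices is denoted by $\cS$, and $\|\cdot\|$ is the operator norm. Let $\Phi$ be the standard fundamental solution of $-\Delta$. For a function $v$ on $\bZ^d$ set
$$
\Delta_1v(y)=\sum_{z\in\bZ^d,\,|z-y|=1}(v(z)-v(y)).
$$
The {\em $\varepsilon$-rescaling\/} of $v$ is the function on $\bR^d$ which equals $\varepsilon^2v(x/\varepsilon)$ on $\varepsilon\bZ^d$ and is multilinear in each cell of this lattice.

Put $n$ chips at the origin of $\bZ^d$. A site with at least $2d$ chips may topple, sending one chip to each neighbor. The process ends after finitely many topplings. The final configuration $s_n$ and the number $v_n(y)$ of topplings at $y$, called the odometer, do not depend on the order of topplings. Thus
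$$
s_n=n1_{\{0\}}+\Delta_1v_n,\qquad 0\le s_n\le 2d-1 .
$$
We use three known facts.

(a) The least action principle \cite{FLP}: if $v:\bZ^d\to\{0,1,2,\dots\}$ and $n1_{\{0\}}+\Delta_1v\le2d-1$, then $v\ge v_n$.

(b) The outer bound \cite{LP}: $v_n(y)=0$ for $|y|\ge N(d)n^{1/d}$.

(c) The asymptotics of the lattice Green function \cite[Chapter 4]{LL}: there is a function $G$ on $\bZ^d$ such that $\Delta_1G=-1_{\{0\}}$ and $|G(y)-\Phi(y)|\le N(d)|y|^{-d}$ for $y\neq0$.

Let $u_n$ be the $n^{-1/d}$-rescaling of $v_n$. Set $\bar s_n(x)=s_n(y)$ if $n^{1/d}x\in y+[-1/2,1/2)^d$, and set
$$
\alpha=\frac{2}{d(3d+5)} .
$$

\begin{theorem}\label{thm:main}
There are a compactly supported measurable function $s:\bR^d\to[0,2d-1]$ and constants $N$ and $n_0$, depending only on $d$, such that, with
$$
u=\Phi-\Phi*s,\qquad \cO=\{0\}\cup\{x\ne0:u(x)>0\},
$$
the following holds for all $n\ge n_0$.

(i) For $|x|\ge n^{-1/d}$,
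$$
|u_n(x)-u(x)|\le Nn^{-\alpha}+Nn^{-2/d}|x|^{-d}.
$$

(ii) For any $\varphi\in C_0^\infty(\bR^d)$,
$$
\Big|\int_{\bR^d}\varphi\,(\bar s_n-s)\,dx\Big|\le Nn^{-\alpha/2}\int_{\bR^d}|D\varphi|\,dx .
$$

(iii) With $\lambda_n=1+Nn^{-\alpha/2}$,
$$
\lambda_n^{-1}\cO\subset\{u_n>0\}\subset\lambda_n\cO .
$$
\end{theorem}

This theorem is proved in Section \ref{sec:main}. By (ii), $s$ is the limit found in \cite{PS1}. The convergence theorem of \cite{PS1} is not used in the proof.

\begin{remark}
Approximating the indicator of a cube $Q$ of side $r$ by smooth functions, we get from (ii) that
$$
\Big|\fint_Q(\bar s_n-s)\,dx\Big|\le Nn^{-\alpha/2}r^{-1}.
$$
So $s$ gives the density of chips uniformly over cubes which are smaller than the pile by a power of $n$.
\end{remark}

\begin{example}
The lattice points of $n^{1/d}\{u_n>0\}$ are exactly the sites which topple. For $d=2$ we have $\alpha=1/11$. Hence the largest distance from the origin to a toppled site is $c\sqrt n+O(n^{5/11})$, where $c=\sup_{x\in\cO}|x|$.
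\end{example}

Call a function $v:\bZ^d\to\bZ$ {\em stable\/} in $X\subset\bZ^d$ if $\Delta_1v\le2d-1$ in $X$. Call it {\em recurrent\/} in $X$ if there is no finite nonempty $E\subset X$ such that $v-1_E$ is stable in $E$. Subtracting $1_E$ does not increase $\Delta_1v$ outside $E$. Therefore (a) implies that
\begin{equation}\label{eq:rec}
v_n\ \text{is recurrent in}\ \{v_n>0\}\setminus\{0\}.
\end{equation}

Now let $\Omega\subset\bR^d$ be a bounded convex open set and let $X_\varepsilon=\bZ^d\cap\varepsilon^{-1}\Omega$. Consider the sandpile on $X_\varepsilon$ in which chips leaving $X_\varepsilon$ are lost. It is known (see \cite{Dh}) that the identity of its sandpile group is the restriction to $X_\varepsilon$ of $\Delta_1v^\varepsilon$, where $v^\varepsilon$ is integer valued, vanishes outside $X_\varepsilon$, satisfies $0\le\Delta_1v^\varepsilon\le2d-1$ in $X_\varepsilon$, and is recurrent in $X_\varepsilon$. The last property is the absence of forbidden subconfigurations. Let $u^\varepsilon$ be the $\varepsilon$-rescaling of $v^\varepsilon$.

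\begin{theorem}\label{thm:id}
There are a function $u^0\in C(\bar\Omega)$ and constants $N,\varepsilon_0>0$, depending only on $\Omega$, such that for $\varepsilon\in(0,\varepsilon_0]$
$$
\sup_\Omega|u^\varepsilon-u^0|\le N\varepsilon^{1/(2d+4)} .
$$
\end{theorem}

\begin{remark}
We do not claim that the exponents in these theorems are sharp. We also prove nothing about the conjectured piecewise constant structure of $s$.
\end{remark}

Throughout the article
$$
\kappa=3(d+1)/2,
$$
so that $\alpha=1/(d(\kappa+1))$. The letter $N$ stands for constants whose values may vary from line to line. Within a proof they depend only on the data named in the corresponding statement.

\section{Comparison on the lattice in the simplest case}

We first compare two integer-valued functions which are almost touched by paraboloids. In this section $x,y,z\in\bZ^d$. We fix $R\ge2$ and $T\ge0$ and put $H=dR+T$.

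\begin{lemma}\label{lem:patch}
Let $v_2$ be stable in $\{|z|\le R\}$, and assume that for some $p_2\in\bR^d$ and $B\in\cS$
\begin{equation}\label{eq:below}
v_2(z)\ge v_2(0)+p_2\cdot z+\tfrac12Bz\cdot z-T,\qquad |z|\le R .
\end{equation}
Then for any quadratic polynomial $Q$ with $D^2Q\le B-8HR^{-2}I$ there is a function $o:\bZ^d\to\bZ$, stable in $\bZ^d$, such that $Q-H\le o<Q+1$.
\end{lemma}

Proof. For each $y$ choose $k_y\in\bZ^d$ with $|k_y+p_2-DQ(y)|\le d/2$, and set
$$
o_y(x)=v_2(x-y)-v_2(0)+k_y\cdot(x-y)+\lceil Q(y)\rceil,
$$
$$
o(x)=\min\{o_y(x):|x-y|\le R\}.
$$
Then $o(x)\le o_x(x)<Q(x)+1$. By \eqref{eq:below}, for $|x-y|\le R$,
$$
o_y(x)\ge Q(x)+4HR^{-2}|x-y|^2-dR/2-T .
$$
This gives $o\ge Q-H$. It also gives $o_y(x)\ge Q(x)+1$ if $|x-y|\ge R/2$.

Hence the minimum defining $o(x)$ is attained at some $y$ with $|x-y|<R/2\le R-1$. For this $y$ we have $o\le o_y$ at all neighbors of $x$, so that $\Delta_1o(x)\le\Delta_1o_y(x)\le2d-1$. This proves the lemma.

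\begin{lemma}\label{lem:sep}
Let $v_2$ and $B$ be as in Lemma \ref{lem:patch}. Let $v_1$ be recurrent in $\{|z|\le R\}$, and assume that for some $p_1\in\bR^d$ and $A\in\cS$
\begin{equation}\label{eq:above}
v_1(z)\le v_1(0)+p_1\cdot z+\tfrac12Az\cdot z+T,\qquad|z|\le R .
\end{equation}
If $A+\sigma I\le B$, then $\sigma<32HR^{-2}$.
\end{lemma}

Proof. Suppose that $\sigma\ge32HR^{-2}$. Then Lemma \ref{lem:patch} applies to
$$
Q(z)=v_1(0)+p_1\cdot z+\tfrac12Az\cdot z+12HR^{-2}|z|^2
$$
and yields a function $o$. We have $(v_1-o)(0)>-1$, while
$$
v_1-o\le T-3H+H<-1\qquad\text{for } R/2\le|z|\le R.
$$
Thus the set $E$ of maximum points of $v_1-o$ in $\{|z|\le R\}$ lies in $\{|z|<R/2\}$. Since $v_1-o$ is integer valued, the points of $E$ are also maximum points of $v_1-1_E-o$ in $\{|z|\le R\}$. Therefore $\Delta_1(v_1-1_E)\le\Delta_1o\le2d-1$ in $E$. This contradicts recurrence and proves the lemma.

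\section{A priori estimates for a cut-off equation}\label{sec:cut}

In this section $F:\cS\to\bR$ is any nondecreasing function such that $F(M+tI)=F(M)+t$ for all $M\in\cS$ and $t\in\bR$. We fix $K,K_1\ge1$, $\delta\in(0,1]$, and $h\in(0,1/12]$. We also fix a $4\bZ^d$-periodic function $g\in C^2(\bR^d)$ with $|Dg|,|\Delta g|\le K_1$, and set
$$
K_2=2K_1+K,\qquad \mu=\frac{\delta}{32(K_2+1)} .
$$
The constants $N$ in this section depend only on $d$, $K$, and $K_1$.

Let $\Sigma=\{h\le|z|\le2h\}$. For a continuous function $w$, define $F^+[w](x)$ as the infimum of $F(M)$ over all $(p,M)\in\bR^d\times\cS$ such that
\begin{equation}\label{eq:adm}
w(x+z)-w(x)\le p\cdot z+\tfrac12Mz\cdot z\qquad\forall z\in\Sigma .
\end{equation}
Define $F^-[w](x)$ as the supremum of $F(M)$ over all $(p,M)$ for which the opposite inequality holds on $\Sigma$. Both operators commute with translations.

\begin{lemma}\label{lem:F}
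(i) Suppose that for some $p\in\bR^d$, $t\in\bR$, and all $z\in\Sigma$
$$
w(x+z)-w(x)\le\tilde w(x+z)-\tilde w(x)+p\cdot z+\tfrac t2|z|^2 .
$$
Then $F^\pm[w](x)\le F^\pm[\tilde w](x)+t$.

(ii) For any polynomial $P$ of degree at most two,
$$
|F^\pm[w](x)-F(D^2P)|\le4h^{-2}\sup_{B_{2h}(x)}|w-P| .
$$
\end{lemma}

Proof. Assertion (i) is immediate from the definitions. If \eqref{eq:adm} holds for $w=P$, then adding the inequalities for $z$ and $-z$ gives $M\ge D^2P$. Hence $F^+[P]=F(D^2P)$, and similarly $F^-[P]=F(D^2P)$. Now (ii) follows from (i), because $|z|\ge h$ on $\Sigma$. This proves the lemma.

We now make the cut-off. Let $\chi(t)=\max(-1,\min(t,1))$, and for $\theta\in[0,1]$ set
$$
S^\pm[w]=\chi(4F^\pm[w]/\delta),\qquad S_\theta=\theta S^++(1-\theta)S^- .
$$
The principal part of our equation is $\cL=\Delta+\cM$, where
$$
\cM w(x)=\frac{d+2}{(6h)^2}\fint_{B_{6h}(x)}(w(y)-w(x))\,dy .
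$$
On quadratic polynomials $\cM=\Delta/2$. So the mean value inequality for subharmonic functions gives
\begin{equation}\label{eq:M}
|\cM w(x)|\le\tfrac12\sup_{B_{6h}(x)}|\Delta w| .
\end{equation}
Consider the equation
\begin{equation}\label{eq:cut}
\cL w+KS_\theta[w]=\mu^{-1}(w-g)\quad\text{in}\quad\bR^d .
\end{equation}

\begin{lemma}\label{lem:exist}
Equation \eqref{eq:cut} has $4\bZ^d$-periodic solutions $w_\theta$, $\theta\in[0,1]$, which are bounded in $C^2(\bR^d)$ uniformly in $\theta$ (the bound may depend on $h$ and $\delta$). They satisfy
\begin{equation}\label{eq:lip}
|Dw_\theta|\le K_1,\qquad |w_\theta-w_{\theta'}|\le2K\mu|\theta-\theta'|,
\end{equation}
\begin{equation}\label{eq:lap}
|w_\theta-g|\le K_2\mu,\qquad|\Delta w_\theta|\le2(K_2+K).
\end{equation}
\end{lemma}

Proof. Set $J_\theta w=\Lambda w+\cM w+KS_\theta[w]$, where $\Lambda$ is a constant. Suppose that $w\le\tilde w$ and let $c=\tilde w(x)-w(x)$. By Lemma \ref{lem:F} (i) and the definition of $\cM$, at the point $x$
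$$
S_\theta[w]\le S_\theta[\tilde w]+8c\delta^{-1}h^{-2},\qquad
\cM w\le\cM\tilde w+(d+2)ch^{-2}.
$$
Thus $J_\theta$ is order preserving for a large $\Lambda$ independent of $\theta$. Also $J_\theta(w+c)=J_\theta w+\Lambda c$ for constants $c$. Hence $J_\theta$ has Lipschitz constant $\Lambda$ in the supremum norm. Since it commutes with translations, it preserves the space of continuous periodic functions.

On this space the map
$$
w\mapsto(\Lambda+\mu^{-1}-\Delta)^{-1}\big[J_\theta w+\mu^{-1}g\big]
$$
is a contraction with constant $\Lambda/(\Lambda+\mu^{-1})$. Let $w_\theta$ be its fixed point. If the expression in square brackets is changed by at most $c$, the fixed point changes by at most $\mu c$. Translating $g$ and varying $\theta$, we obtain \eqref{eq:lip}. Consequently $J_\theta w_\theta$ is Lipschitz continuous uniformly in $\theta$, and the $C^2$ bound follows from the Schauder estimates.

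At a maximum point of $w_\theta-g$ we have $\cL w_\theta\le\cL g\le2K_1$. So \eqref{eq:cut} yields $w_\theta-g\le K_2\mu$. The minimum is treated in the same way. Then $|\cL w_\theta|\le K_2+K$ by \eqref{eq:cut}, and \eqref{eq:M} gives the second estimate in \eqref{eq:lap}. This proves the lemma.

The next estimate is the central one. It says that for small $h$ the two ways of testing by paraboloids lead to almost the same solution.

\begin{theorem}\label{thm:homotopy}
If $w_1(0)-w_0(0)\ge2\mu$, then $\delta^\kappa\le Nh$.
\end{theorem}

Proof. Take $\tau\in(0,h]$ such that $1/\tau$ is an integer and
\begin{equation}\label{eq:tau}
\big|\tau^{-1}(w_\theta(x+\tau\xi)-w_\theta(x))-\xi\cdot Dw_\theta(x)\big|\le h^2
\end{equation}
for all $x$, $\theta$, and $|\xi|\le1$. By telescoping, there is a $\theta\in[0,1-\tau]$ with $w_{\theta+\tau}(0)-w_\theta(0)\ge2\mu\tau$. Fix this $\theta$ and write $w=w_\theta$. Let
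$$
a=\tfrac14(K_1+K+2d)^{-1},
$$
and for $\xi,q\in\bar B_{a\mu}$ set
$$
\psi_{\xi,q}(x)=\frac{w_{\theta+\tau}(x)-w(x+\tau\xi)}{\tau}-q\cdot x-\frac{a\mu}2|x|^2 .
$$

{\em Step 1. Maximum points.} Write $\psi=\psi_{\xi,q}$. By \eqref{eq:lip}, we have $\psi(0)\ge7\mu/4$, and the first term of $\psi$ is at most $(2K+1)\mu$ everywhere. Hence $\psi$ attains its maximum over $\bR^d$, and any maximum point $x_0$ satisfies $|x_0|\le N$. The sum of the last two terms of $\psi$ is at most $a\mu/2\le\mu/4$. So the first term is at least $3\mu/2$ at $x_0$.

Let $x_1=x_0+\tau\xi$. Subtract the equation for $w$ at $x_1$ from the equation for $w_{\theta+\tau}$ at $x_0$, and divide by $\tau$. This gives
$$
\cL\psi(x_0)+\tfrac32da\mu+K\tau^{-1}\big(S_{\theta+\tau}[w_{\theta+\tau}](x_0)-S_\theta[w](x_1)\big)\ge\tfrac32-K_1a .
$$
Since $x_0$ is a maximum point, Lemma \ref{lem:F} (i) applies to $w_{\theta+\tau}$ and $w(\cdot+\tau\xi)$ with $t=\tau a\mu$. As $4\mu\le\delta$, we get
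\begin{align*}
S_{\theta+\tau}[w_{\theta+\tau}](x_0)&\le S_{\theta+\tau}[w](x_1)+\tau a\\
&=S_\theta[w](x_1)+\tau\big(S^+[w]-S^-[w]\big)(x_1)+\tau a .
\end{align*}
By the choice of $a$ it follows that
$$
1-\cL\psi(x_0)\le K\big(S^+[w]-S^-[w]\big)(x_1)\le2K .
$$

Both $\Delta\psi(x_0)$ and $\cM\psi(x_0)$ are nonpositive, and we draw two conclusions. First, $-\cM\psi(x_0)\le2K$, so that
\begin{equation}\label{eq:flat}
\fint_{B_{6h}(x_0)}|\psi-\psi(x_0)|\,dx\le Nh^2 .
\end{equation}
Second, $(F^+[w]-F^-[w])(x_1)\ge\delta/(4K)$. By Lemma \ref{lem:F} (ii), this implies that for every polynomial $P$ of degree at most two
\begin{equation}\label{eq:rough}
\sup_{B_{2h}(x_1)}|w-P|\ge\frac{\delta h^2}{32K}.
\end{equation}

{\em Step 2. Counting the parameters.} Cover the ball containing all the maximum points by at most $Nh^{-d}$ balls $\bar B_h(y_j)$. Let $E_j$ be the set of $(\xi,q)\in\bar B_{a\mu}\times\bar B_{a\mu}$ for which $\psi_{\xi,q}$ has a maximum point in $\bar B_h(y_j)$. The sets $E_j$ are compact and cover $\bar B_{a\mu}\times\bar B_{a\mu}$.

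Suppose that $E_j\ne\emptyset$. Then \eqref{eq:rough} holds with $B_{4h}(y_j)$ in place of $B_{2h}(x_1)$. Apply Lemma \ref{lem:interp} of the Appendix to $h^{-2}w(y_j+h\,\cdot)$, whose Laplacian is bounded by \eqref{eq:lap}. We find an index $i=i(j)$ such that for all affine functions $\ell$
\begin{equation}\label{eq:nonaff}
\fint_{B_{5h}(y_j)}|D_iw-\ell|\,dx\ge N^{-1}\delta^{(d+1)/2}h .
\end{equation}

On the other hand, let $(\xi,q),(\xi',q')\in E_j$. The term $w_{\theta+\tau}$ cancels in $\psi_{\xi,q}-\psi_{\xi',q'}$. Hence \eqref{eq:flat} and \eqref{eq:tau} show that for some constant $c$
$$
\fint_{B_{5h}(y_j)}\big|(\xi'-\xi)\cdot Dw(x)+(q'-q)\cdot x-c\big|\,dx\le Nh^2 .
$$
If $\xi'=\xi$, this gives $|q'-q|\le Nh$. If $\xi'-\xi$ is parallel to $e_i$, then together with \eqref{eq:nonaff} it gives $|\xi'-\xi|\le Nh\delta^{-(d+1)/2}$.

Thus each section of $E_j$ with fixed $\xi$ has measure at most $Nh^d$. By Fubini's theorem, the projection of $E_j$ on the $\xi$-space has measure at most $N\mu^{d-1}h\delta^{-(d+1)/2}$. Summing the measures of the $E_j$, we obtain
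$$
\mu^{2d}\le N\mu^{d-1}h\,\delta^{-(d+1)/2}.
$$
Since $\delta\le N\mu$, this is the assertion of the theorem.

\section{Interior estimates for two sandpiles}

Call $A\in\cS$ an {\em upper $h$-Hessian\/} of a $C^2$ function $U$ at $x$ if
$$
U(x+z)\le U(x)+DU(x)\cdot z+\tfrac12Az\cdot z\qquad\text{for }|z|\le h .
$$
Lower $h$-Hessians are defined by the opposite inequality.

\begin{theorem}\label{thm:touch}
For any $K_0\ge1$ there is an $N_0=N_0(d,K_0)\ge12$ with the following property. Let $U,V\in C^2(\bar B_3)$ satisfy
$$
U\le V,\qquad U(0)=V(0),\qquad|V|,|\Delta U|,|\Delta V|\le K_0 .
$$
Let $\delta\in(0,1]$, $h=\delta^\kappa/N_0$, and $Z=\bar B_1\cap\{V-U\le\delta\}$. Then there are an upper $h$-Hessian $A$ of $U$ at a point within distance $h$ of $Z$ and a lower $h$-Hessian $B$ of $V$ at a point of $B_2$ such that $A\le B+\delta I$.
\end{theorem}

Proof. Multiply $V$ by a fixed function in $C_0^\infty(B_2)$ equal to one on $B_1$, and let $g$ be the $4\bZ^d$-periodic extension of the product. By the interior gradient estimate, $|Dg|,|\Delta g|\le K_1=K_1(d,K_0)$. Set $K=2K_0+d+1$. Take $N_0\ge12$ larger than the constant $N$ in Theorem \ref{thm:homotopy}, which does not depend on $F$.

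Let $\cA$ and $\cB$ be the sets of all upper and lower $h$-Hessians of the kind described in the statement. The set $\cA$ is nonempty and bounded from below. Suppose that the assertion is false, and define
$$
F(M)=\delta/2+\sup_{A\in\cA}\lambda_{\min}(M-A),
$$
where $\lambda_{\min}$ is the least eigenvalue. This function is of the type considered in Section \ref{sec:cut}. Moreover, $F\ge\delta/2$ on $\cA$ and $F\le-\delta/2$ on $\cB$. We claim that
\begin{equation}\label{eq:strict}
F^+[U]\ge\delta/2\quad\text{on }Z,\qquad F^-[V]\le-\delta/2\quad\text{on }\bar B_1 .
\end{equation}
Indeed, let $x\in Z$ and let $(p,M)$ satisfy \eqref{eq:adm} with $w=U$. Then the maximum of $U(x+z)-p\cdot z-\frac12Mz\cdot z$ over $|z|\le2h$ is attained at some $z_0$ with $|z_0|\le h$. So $M$ is an upper $h$-Hessian of $U$ at $x+z_0$, and $M\in\cA$. The second inequality is proved in the same way.

Take $w_0$ and $w_1$ from Lemma \ref{lem:exist}. We show that
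\begin{equation}\label{eq:ends}
w_1(0)\ge V(0)+\mu,\qquad w_0(0)\le V(0)-\mu .
\end{equation}
If the first inequality fails, the maximum of $U-w_1-\delta|x|^2/8$ over $\bar B_1$ exceeds $-\mu$. Let it be attained at $x_0$. Since $g=V$ on $\bar B_1$, \eqref{eq:lap} gives
$$
(V-U)(x_0)+\delta|x_0|^2/8<(K_2+1)\mu=\delta/32 .
$$
Hence $x_0\in Z$, $|x_0|<1/2$, and $B_{6h}(x_0)\subset B_1$. By Lemma \ref{lem:F} (i) and \eqref{eq:strict}, we have $F^+[w_1](x_0)\ge\delta/4$, so that $S^+[w_1](x_0)=1$. By \eqref{eq:M},
$$
\cL w_1(x_0)\ge\cL U(x_0)-d\ge1-K .
$$
Now \eqref{eq:cut} gives $w_1(x_0)\ge V(x_0)+\mu\ge U(x_0)+\mu$, which is a contradiction.

If the second inequality in \eqref{eq:ends} fails, the maximum of $w_0-V-\delta|x|^2/8$ over $\bar B_1$ exceeds $-\mu$. As above, it is attained at a point of $B_{1/2}$. At this point $S^-[w_0]=-1$ and $\cL w_0\le K-1$. Then $w_0\le V-\mu$ there, which is again a contradiction.

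By \eqref{eq:ends} and Theorem \ref{thm:homotopy}, $\delta^\kappa\le Nh$. This contradicts the choice of $N_0$ and proves the theorem.

We now combine this with Lemma \ref{lem:sep}.

\begin{theorem}\label{thm:local}
Let $\varepsilon,\rho,T>0$, $\sigma\in(0,1]$, $K_0\ge1$, and $x_0\in\bR^d$. For $i=1,2$ let $\varepsilon_i\in[\varepsilon/2,\varepsilon]$, let $\hat u_i$ be the $\varepsilon_i$-rescaling of a function $\hat v_i:\bZ^d\to\bZ$, and let $U_i\in C^2(\bar B_{3\rho}(x_0))$. Assume that in $\bar B_{3\rho}(x_0)$

(i) $|\hat u_i-U_i|\le T\varepsilon^2$, $\|D^2U_i\|\le T$, and $|\Delta U_i|\le K_0$;

(ii) $|U_2-P|\le K_0\rho^2$ for a harmonic polynomial $P$ of degree at most two;

(iii) $U_1-U_2\le\ell-\sigma|x-x_0|^2$ for an affine function $\ell$, with equality at $x_0$.

Assume also that

(iv) $\hat v_2$ is stable in $\{y:\varepsilon_2y\in B_{3\rho}(x_0)\}$, and $\hat v_1$ is recurrent in $\{y:\dist(\varepsilon_1y,Y)\le\sigma\rho\}$, where
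$$
Y=\bar B_\rho(x_0)\cap\{U_1-U_2\ge\ell-2\sigma\rho^2\}.
$$

Then, with $N=N(d,K_0)$,
\begin{equation}\label{eq:local}
1\le N\varepsilon\rho^{-1}\sigma^{-\kappa-1}+NT\varepsilon^2\rho^{-2}\sigma^{-2\kappa-1}.
\end{equation}
\end{theorem}

Proof. Apply Theorem \ref{thm:touch}, with $\delta=\sigma$ and with $K_0+2d$ in place of $K_0$, to
$$
U(x)=\rho^{-2}(U_1-\ell-P)(x_0+\rho x)+\sigma|x|^2,\quad
V(x)=\rho^{-2}(U_2-P)(x_0+\rho x).
$$
Return to the original variables and put $h=\rho\sigma^\kappa/N_0$. We obtain an upper $h$-Hessian $A$ of $U_1$ at a point $x_1$ with $\dist(x_1,Y)\le h$, and a lower $h$-Hessian $B$ of $U_2$ at a point $x_2\in B_{2\rho}(x_0)$, such that $A+\sigma I\le B$. Since
$$
D^2U_1(x_1)\le A\le B\le D^2U_2(x_2),
$$
we have $\|A\|,\|B\|\le T$.

If $h\le4d\varepsilon$, then \eqref{eq:local} is trivial. Otherwise let $R=h/(2\varepsilon)\ge2$, and let $\varepsilon_1y_1$ be a point of $\varepsilon_1\bZ^d$ nearest to $x_1$. The paraboloid with Hessian $A$ touching $U_1$ at $x_1$ lies above $\hat u_1-T\varepsilon^2$ in $\bar B_h(x_1)$. At $\varepsilon_1y_1$ it exceeds $\hat u_1$ by at most $NT\varepsilon^2$. Hence $\hat v_1(y_1+\cdot)$ satisfies \eqref{eq:above} with $NT$ in place of $T$. It is recurrent in $\{|z|\le R\}$ by (iv), because $2h\le\sigma\rho$.

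In the same way, a translate of $\hat v_2$ is stable in $\{|z|\le R\}$ and satisfies \eqref{eq:below} with $NT$ in place of $T$. Lemma \ref{lem:sep} gives $\sigma\le N(R^{-1}+TR^{-2})$, which is \eqref{eq:local}. This proves the theorem.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix a radial function $\zeta\in C_0^\infty(B_{1/2})$ with $\zeta\ge0$ and unit integral. Set
$$
f_n(x)=\sum_{y\in\bZ^d}s_n(y)\zeta(n^{1/d}x-y),\qquad W_n=-\Phi*f_n .
$$
By (b), there is an $L=L(d)\ge2$ such that all $u_n$ and $f_n$ vanish outside $B_{L-1}$. The functions $W_n$ are smooth, and
$$
\int f_n\,dx=1,\qquad0\le\Delta W_n=f_n\le N,\qquad|DW_n|\le N .
$$
The potential of $n\zeta(n^{1/d}\,\cdot)$ equals $\Phi$ for $|x|\ge n^{-1/d}$. So Lemma \ref{lem:pot} (i), applied to $v_n$, shows that for such $x$ and $n\ge2$
\begin{equation}\label{eq:sur}
\|D^2(\Phi+W_n)\|+n^{2/d}|u_n-\Phi-W_n|\le N(|x|^{-d}+\ln n).
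\end{equation}

{\em Step 1. Two piles of comparable size.} We claim that, for large $n$ and $n_1,n_2\in[n,2n]$,
\begin{equation}\label{eq:cauchy}
W_{n_1}-W_{n_2}\le Nn^{-\alpha}\quad\text{in}\quad\bar B_L .
\end{equation}
Set $\varepsilon=n^{-1/d}$, $\varepsilon_i=n_i^{-1/d}$, $\hat v_i=v_{n_i}$, $U_i=\Phi+W_{n_i}$, and
$$
\gamma=\frac{3d+2}{3d+4},\qquad\delta=\Theta\varepsilon^{1/(\kappa+1)}=\Theta n^{-\alpha}.
$$
The constant $\Theta\ge1$ will be chosen at the end of this step, and until then the constants $N$ do not depend on it. We take $n$ so large that $\delta\ln n\le1$. Note that
\begin{equation}\label{eq:gamma}
\gamma(2\kappa+1)=3d+2,\qquad\gamma(\kappa+1)\ge d+1 .
\end{equation}

Let $\phi(x)=|x|^{2-\gamma}$, and let $x_0$ be a maximum point of $W_{n_1}-W_{n_2}+\delta\phi$ in $\bar B_L$. Put $r=|x_0|$ and $m=(W_{n_1}-W_{n_2})(x_0)$. It suffices to prove that $m\le N\delta$. If $r\ge L-1$, this follows from \eqref{eq:sur}. So let $r<L-1$.

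No smooth function touches $\phi$ from above at the origin, so $r>0$. The inequality $\delta\Delta\phi(x_0)\le f_{n_2}(x_0)$ gives $\delta r^{-\gamma}\le N$. By \eqref{eq:gamma} it follows that
\begin{equation}\label{eq:r}
r^{d+1}\ge\varepsilon/N .
\end{equation}
In particular, $r\ge2\varepsilon$ for large $n$.

We apply Theorem \ref{thm:local} with
$$
\rho=cr^{d+1},\qquad\sigma=c\delta r^{-\gamma},\qquad T=Nr^{-d}\ln n .
$$
Here $c=c(d)>0$ is so small that $3\rho\le\min(r/2,1)$, $\sigma\le1$, and $\delta D^2\phi\ge2\sigma I$ in $B_{3\rho}(x_0)$. Assumption (i) follows from \eqref{eq:sur}. Assumption (ii) follows from Lemma \ref{lem:pot} (ii) and the bound $|D^3\Phi|\le N/\rho$ in $B_{3\rho}(x_0)$. In both of them $K_0$ depends only on $d$. Assumption (iii) holds with
$$
\ell(x)=m-\delta D\phi(x_0)\cdot(x-x_0).
$$

We turn to (iv). The function $\hat v_2$ is stable everywhere. We have $\sigma\rho\le N\delta$, $|D\phi(x_0)|\le N$, and $|D(U_1-U_2)|\le N$. Hence $U_1-U_2\ge m-N\delta$ at all points within distance $\sigma\rho$ of $Y$. By \eqref{eq:r}, $T\varepsilon^2\le N\varepsilon\le N\delta$. Since $u_{n_2}\ge0$, at those points
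$$
u_{n_1}\ge u_{n_1}-u_{n_2}\ge m-N_1\delta,\qquad N_1=N_1(d).
$$

Suppose that $m>N_1\delta$. Then (iv) holds by \eqref{eq:rec}. By \eqref{eq:local}, \eqref{eq:gamma}, and the inequality $r\le L$,
$$
1\le N\varepsilon\delta^{-\kappa-1}+N\varepsilon^2\delta^{-2\kappa-2}\,\delta\ln n\le N/\Theta .
$$
This is false for a sufficiently large $\Theta=\Theta(d)$. For this $\Theta$ we have $m\le N_1\delta$, and \eqref{eq:cauchy} follows.

{\em Step 2. Assertions (i) and (ii).} The function $W_{n_1}-W_{n_2}$ is harmonic outside $B_L$. It tends to zero at infinity, because $f_{n_1}$ and $f_{n_2}$ have the same integral. So \eqref{eq:cauchy} holds in $\bR^d$. We may also interchange $n_1$ and $n_2$. Summing over dyadic ranges of $n$, we find a function $W$ such that for large $n$
$$
\sup_{\bR^d}|W_n-W|\le Nn^{-\alpha}.
$$
Then $f_n\to s:=\Delta W$ weakly-$*$ in $L_\infty$, and $W=-\Phi*s$. Together with \eqref{eq:sur} this proves (i).

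The gradient estimate for Poisson's equation in balls of radius $n^{-\alpha/2}$ gives $|D(W_n-W)|\le Nn^{-\alpha/2}$. Integrating by parts, we obtain (ii) with $f_n$ in place of $\bar s_n$. The function $\bar s_n-f_n$ is bounded and has zero mean on each of the cubes used to define $\bar s_n$. So by Poincar\'e's inequality
$$
\Big|\int\varphi(\bar s_n-f_n)\,dx\Big|\le Nn^{-1/d}\int|D\varphi|\,dx .
$$
This proves (ii), which also implies that $0\le s\le2d-1$.

{\em Step 3. Assertion (iii).} Since $u(x)\to\infty$ as $x\to0$, there is an $r_0=r_0(d)>0$ such that $u\ge1$ for $0<|x|\le3dr_0$. In particular, $B_{r_0}\subset\cO$. By (i), for large $n$ the function $u_n$ is positive at a lattice point $y$ with $2dr_0\le|y|\le3dr_0$. Lemma \ref{lem:mono} with $t=1$ then shows that $u_n>0$ in $B_{r_0}$.

We claim that there is an $N_2=N_2(d)$ such that, if $N_2k^{-1/d}\le t\le1/2$, then
\begin{equation}\label{eq:push}
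|x|\ge r_0,\quad u_k(x)>0\quad\Longrightarrow\quad u_k((1-t)x)\ge t^2/N_2 .
\end{equation}
Indeed, $u_k$ is positive at a vertex of a cell containing $x$. Let $c_0=r_0/(4d)$, and apply Lemma \ref{lem:growth} at this vertex with $R=c_0tk^{1/d}/2$. If $N_2$ is large, we get a point $y\in k^{-1/d}\bZ^d$ with $|y-x|\le c_0t$ and $u_k(y)\ge c_0^2t^2/(16d)$. Every vertex $z$ of a cell containing $(1-t)x$ satisfies
$$
|z-(1-t)y|\le2c_0t\le t|y|/d .
$$
So $u_k(z)\ge u_k(y)$ by Lemma \ref{lem:mono}, and \eqref{eq:push} follows. Letting $k\to\infty$, we see that \eqref{eq:push} also holds for $u$, with any $t\in(0,1/2]$.

By (i), $|u_n-u|\le N_3n^{-\alpha}$ for $|x|\ge r_0/2$. Define $t$ by $1-t=\lambda_n^{-1}$. If the constant in $\lambda_n$ is large enough, then for all large $n$ we have $t^2/N_2>N_3n^{-\alpha}$ and $N_2n^{-1/d}\le t\le1/2$.

Let $|x|\ge r_0$. If $u_n(x)>0$, then \eqref{eq:push} gives $u(x/\lambda_n)>0$. If $u(x)>0$, then \eqref{eq:push} for $u$ gives $u_n(x/\lambda_n)>0$. If $|x|<r_0$, then $x/\lambda_n$ belongs to both $\cO$ and $\{u_n>0\}$. This proves (iii) and completes the proof.

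\section{Proof of Theorem \ref{thm:id}}

Write $r(x)=\dist(x,\Omega^c)$ and $\Omega_\delta=\{r>\delta\}$. We first show that for $\varepsilon\le1$
\begin{equation}\label{eq:barrier}
-N(r+\varepsilon)\le u^\varepsilon\le0 .
\end{equation}
The upper bound is the discrete maximum principle. For the lower bound, take a supporting hyperplane of $\Omega$. Let $t(x)$ be $\varepsilon$ plus the signed distance to it, counted positive in $\Omega$. The polynomial $d\,t(t-{\rm diam}\,\Omega-2)$ has Laplacian $2d$. It is nonpositive on $\varepsilon X_\varepsilon$ and at the neighboring lattice points. Hence it lies below $u^\varepsilon$ on $\varepsilon X_\varepsilon$. Since the hyperplane is arbitrary, \eqref{eq:barrier} follows.

The sum of $\Delta_1v^\varepsilon$ over $\bZ^d$ is zero, and $\Delta_1v^\varepsilon\le0$ outside $X_\varepsilon$. Therefore
\begin{equation}\label{eq:mass}
\sum_{y\notin X_\varepsilon}|\Delta_1v^\varepsilon(y)|\le N\varepsilon^{-d}.
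\end{equation}

Let $\varepsilon_1,\varepsilon_2\in[\varepsilon/2,\varepsilon]$ and $\delta=\Theta\varepsilon^{1/(2d+4)}$, where $\Theta\ge1$ will be chosen below. Take $\varepsilon$ so small that $\delta\le1/12$, $\delta\ln(2/\varepsilon)\le1$, and $\Omega_{2\delta}\neq\emptyset$. Let $U_i$ be the function which Lemma \ref{lem:pot} (i) associates with $v^{\varepsilon_i}$ and $\varepsilon_i$.

By that lemma and \eqref{eq:mass}, assumption (i) of Theorem \ref{thm:local} holds in $\Omega_{\delta/2}$ with $T=N\delta^{-d}$. Since $T\varepsilon^2\le N\delta$, \eqref{eq:barrier} gives $|U_i|\le Nr$ there.

Write $U_i=-\Phi*f_i+H_i$, where the first term is the contribution of the sites of $X_{\varepsilon_i}$. Then $|f_i|\le N$, $|D\Phi*f_i|\le N$, and $H_i$ is harmonic in $\Omega_{\delta/2}$. For $x_0\in\Omega_{2\delta}$ the oscillation of $H_i$ in $B_{r(x_0)/2}(x_0)$ is at most $Nr(x_0)$. Hence $|D^3H_i|\le N\delta^{-2}$ in $B_{3\delta^2}(x_0)$. Together with Lemma \ref{lem:pot} (ii), this gives assumption (ii) of Theorem \ref{thm:local} with $\rho=\delta^2$.

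Let $x_0$ be a maximum point of $U_1-U_2+\delta|x|^2$ in $\bar\Omega_\delta$. If $x_0\in\Omega_{2\delta}$, then assumptions (iii) and (iv) hold with $\sigma=\delta$, and \eqref{eq:local} yields
$$
1\le N\varepsilon\delta^{-(3d+9)/2}+N\varepsilon^2\delta^{-4d-8}\le N/\Theta ,
$$
where $N$ does not depend on $\Theta$. Fix $\Theta$ so large that this is false. Then $r(x_0)\le2\delta$, and so $U_1-U_2\le N\delta$ in $\bar\Omega_\delta$.

Interchanging the indices, and using \eqref{eq:barrier} outside $\Omega_\delta$, we obtain
$$
|u^{\varepsilon_1}-u^{\varepsilon_2}|\le N\varepsilon^{1/(2d+4)}\quad\text{in}\quad\bar\Omega .
$$
Summation over dyadic ranges of $\varepsilon$ proves the theorem.

\section{Appendix}

Here $\zeta$ is the function fixed in Section \ref{sec:main}.

\begin{lemma}\label{lem:interp}
Let $w\in C^2(\bar B_5)$, $|\Delta w|\le K_0$, and $\eta\in(0,1]$. Suppose that there are affine functions $\ell_i$ such that $\int_{B_5}|D_iw-\ell_i|\,dx\le\eta$ for $i=1,\dots,d$. Then there is a polynomial $P$ of degree at most two such that $|w-P|\le N(d,K_0)\eta^{2/(d+1)}$ in $B_4$.
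\end{lemma}

Proof. Write $\ell_i(x)=b_i+\sum_jc_{ij}x_j$ and let $A=\int\zeta D^2w\,dx$. Then $A\in\cS$, $|{\rm tr}\,A|\le K_0$, and
$$
|A_{ij}-c_{ij}|=\Big|\int(D_iw-\ell_i)D_j\zeta\,dx\Big|\le N\eta .
$$
So $\tilde w=w-b\cdot x-\frac12Ax\cdot x$ satisfies $|\Delta\tilde w|\le2K_0$ and $\int_{B_5}|D\tilde w|\,dx\le N\eta$. By the Sobolev--Poincar\'e inequality, $\|\tilde w-c\|_{L_{d/(d-1)}(B_5)}\le N\eta$ for a constant $c$. For $x\in B_4$ and $\rho\in(0,1]$, the mean value inequality and H\"older's inequality give
$$
|\tilde w(x)-c|\le N\rho^2+\fint_{B_\rho(x)}|\tilde w-c|\,dy\le N\rho^2+N\rho^{1-d}\eta .
$$
Taking $\rho=\eta^{1/(d+1)}$ proves the lemma.

\begin{lemma}\label{lem:pot}
(i) Let $v$ be a finitely supported function on $\bZ^d$ and let $\hat u$ be its $\varepsilon$-rescaling. Let $U=-\Phi*f$, where $f(x)=\sum_y\Delta_1v(y)\zeta(x/\varepsilon-y)$. Then for all $x\in\bR^d$
$$
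\|D^2U(x)\|+\varepsilon^{-2}|\hat u(x)-U(x)|\le N(d)\sum_y\frac{|\Delta_1v(y)|}{(1+|x/\varepsilon-y|)^{d}} .
$$

(ii) Let $f$ be any measurable function with compact support and $|f|\le1$. Then in any ball $B_{3\rho}(x_0)$ the function $\Phi*f$ differs by at most $N(d)\rho^2$ from a harmonic polynomial of degree at most two.
\end{lemma}

Proof. (i) Since $\int f\,dx=0$, scaling reduces the assertion to $\varepsilon=1$, also when $d=2$. The function $\Psi=\Phi*\zeta$ is smooth and equals $\Phi$ outside $B_{1/2}$. Hence $\|D^2\Psi(x)\|\le N(1+|x|)^{-d}$. By (c), the same bound holds for $|G-\Psi|$ on $\bZ^d$. Furthermore,
$$
U=-\sum_y\Delta_1v(y)\Psi(\cdot-y),\qquad v=-\sum_y\Delta_1v(y)G(\cdot-y).
$$
This gives the estimate of $D^2U$ everywhere and that of $\hat u-U$ on $\bZ^d$. In each cell, $U$ differs from its multilinear interpolant by at most $N\sup\|D^2U\|$, and the right-hand side of the estimate varies by a bounded factor. So the estimate holds everywhere.

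(ii) In $B_{3\rho}(x_0)$ the gradient of the potential of $f1_{B_{6\rho}(x_0)}$ is bounded by $N\rho$. The potential of the rest of $f$ is harmonic in this ball, and its third-order derivatives there are bounded by $N/\rho$. It remains to use Taylor's formula. This proves the lemma.

\begin{lemma}\label{lem:mono}
If $y,z\in\bZ^d$, $t\in[0,1]$, and $|z-(1-t)y|\le t|y|/d$, then $v_n(z)\ge v_n(y)$.
\end{lemma}

Proof. Write $v=v_n$. We first show that $v(y')\ge v(y)$ whenever $|y'|<|y|$ and $y-y'$ is $e_i$ or $e_i-e_j$. The reflection $\pi$ interchanging $y$ and $y'$ preserves $\bZ^d$. Let $\Pi$ be the open half-space bounded by its mirror and containing $y$. Then $0\notin\Pi$. Define $\tilde v=\min(v,v\circ\pi)$ in $\Pi$ and $\tilde v=v$ elsewhere.

Where $\tilde v=v$, we have $\Delta_1\tilde v\le\Delta_1v$. Suppose that $\tilde v(x)<v(x)$, so that $x\in\Pi$. A neighbor of $x$ lies in $\Pi$, or lies on the mirror, or equals $\pi x$. In each case $\tilde v\le v\circ\pi$ at this neighbor. Hence $\Delta_1\tilde v(x)\le\Delta_1v(\pi x)\le2d-1$. By (a), $\tilde v\ge v$, and so $v(y')\ge v(y)$.

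Now let $|y|_k$ be the sum of the $k$ largest of the numbers $|y_i|$. This is a norm lying between $|y|/\sqrt d$ and $\sqrt d\,|y|$. So the hypothesis implies that $|z|_k\le|y|_k$ for all $k$. The function $v$ is invariant under permutations and sign changes of the coordinates. We may therefore assume that $z_1\ge\dots\ge z_d\ge0$, that all $y_i\ge0$, and that
$$
y_1+\dots+y_k\ge z_1+\dots+z_k,\qquad k=1,\dots,d .
$$

If $y\ne z$, let $i$ be the first index with $y_i\neq z_i$. Then $y_i>z_i$. If $y_j\ge z_j$ for all $j$, replace $y$ with $y-e_i$. Otherwise let $j$ be the first index with $y_j<z_j$. Then $j>i$ and $y_i\ge y_j+2$, and we replace $y$ with $y-e_i+e_j$. Each such step preserves the above inequalities, decreases $|y|$, and does not decrease $v(y)$. After finitely many steps $y=z$. This proves the lemma.

\begin{lemma}\label{lem:growth}
If $x\in\bZ^d$, $v_n(x)>0$, and $1\le R\le|x|-2$, then $v_n(y)\ge R^2/(4d)$ for some $y$ with $|y-x|\le R+2$.
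\end{lemma}

Proof. Let $w(z)=v_n(z)+v_n(z+e_1)$ and $X=\{z:|z-x|<R,\ w(z)>0\}$. For $z\in X$ neither $z$ nor $z+e_1$ is the origin, and
$$
\Delta_1w(z)=s_n(z)+s_n(z+e_1)\ge1 .
$$
Indeed, if one of the two sites never topples, it keeps a chip received from the other. If both topple and both end up empty, then $E=\{z,z+e_1\}$ contradicts \eqref{eq:rec}.

Thus $w(z)-|z-x|^2/(2d)$ is discretely subharmonic in $X$ and positive at $x$. By the maximum principle it is positive at some $z\notin X$ adjacent to $X$. Then $w(z)>0$, so that $R\le|z-x|\le R+1$ and $w(z)\ge R^2/(2d)$. One of the sites $z$ and $z+e_1$ is the required $y$. This proves the lemma.

\end{document}
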